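\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[A coarsely embeddable counterexample]{A coarsely embeddable counterexample to the Baum--Connes conjecture with coefficients}
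\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group that is coarsely embeddable into Hilbert space and does not satisfy the Baum--Connes conjecture with commutative coefficients. A split extension of this group by an elementary abelian group has a $\gamma$-element, contains no expander, and does not satisfy the Baum--Connes conjecture without coefficients.
\end{abstract}

\maketitle

\section{Introduction}

The Baum--Connes conjecture \cite{BCH} predicts that an assembly map computes the $K$-theory of reduced group $C^*$-algebras and reduced crossed products. Injectivity of this map implies the Novikov conjecture, and it holds for every group that is coarsely embeddable into Hilbert space \cite{Yu,STY}. Such a group has a $\gamma$-element \cite{Tu2}, which Tian, Xie and Yu used to prove a relative version of injectivity \cite{TXY}. Surjectivity holds when the embedding comes from a proper affine isometric action \cite{HK}, and any coarse embedding suffices for surjectivity of the coarse assembly map \cite{Yu}. On the other hand, the counterexamples of Higson, Lafforgue and Skandalis \cite{HLS} and the recent counterexample without coefficients in \cite{OAI} rest on expanders, which a coarse embedding excludes. It is therefore natural to ask whether coarse embeddability implies the full conjecture. In this article we show that it does not (Theorem \ref{thm:A}).

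To describe the problem, let $G$ be a countable discrete group and $A$ a separable $G$-$C^*$-algebra. The assembly map is
\[
\mu\colon KK_*^G(\underline EG,A)\longrightarrow K_*(A\rtimes_rG).
\]
When $G$ has a $\gamma$-element, $\mu$ is injective, and it is surjective exactly when $\gamma$ acts as the identity on $K_*(A\rtimes_rG)$. Property (T) can force $\gamma\neq1$ in $KK^G(\C,\C)$, but this alone does not obstruct surjectivity, as hyperbolic groups show \cite{La}. To our knowledge, no example was known in which $\gamma$ fails to act as the identity on the $K$-theory of a reduced crossed product.

The difficulty is the absence of a spectral gap. For an expander sequence $(X_n)$ of finite quotients of a free group $F$, the trivial representation is isolated among the representations of $F$ weakly contained in the spaces $\ell^2(X_n)$. The resulting Kazhdan projection is the model for the obstructions in \cite{HLS,OAI}. If the sequence is coarsely embeddable, the trivial representation is not isolated, and there is no such projection.

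Our main new idea is to recover the spectral gap by taking an intersection. We construct finitely many coarsely embeddable sequences of finite quotients of $F$ such that the trivial representation is isolated among the representations weakly contained in \emph{each} of them (Proposition \ref{prop:gap}). Near the trivial representation, the representations coming from the $i$-th sequence are invariant under an involution $\tau_i$ of $F$. These involutions generate $\Aut(F)$, which has property (T) \cite{KKN}. We then place all the sequences in one coarsely embeddable small cancellation group. The Baum--Connes conjecture would give a vanishing statement for every union of the sequences. The Mayer--Vietoris sequence carries this statement to their intersection, where the Kazhdan projection contradicts it.

\begin{thm}\label{thm:A}
There exist a finitely generated group $\Gamma$, coarsely embeddable into Hilbert space, and a compact metrizable $\Gamma$-space $\Xi$ such that
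\[
\mu\colon KK_*^\Gamma(\underline E\Gamma,C(\Xi))\longrightarrow K_*(C(\Xi)\rtimes_r\Gamma)
\]
is not surjective, even after tensoring with $\Q$.
\end{thm}

The coefficients can be absorbed into an abelian extension.

\begin{thm}\label{thm:B}
For the group $\Gamma$ of Theorem \ref{thm:A}, there is a finitely generated group $G=V\rtimes\Gamma$, with $V$ elementary abelian, such that:
\begin{enumerate}
\item $G$ has a $\gamma$-element and contains no weakly embedded expander;
\item $\mu\colon K_*^G(\underline EG)\to K_*(C_r^*(G))$ is not surjective, even after tensoring with $\Q$.
\end{enumerate}
In particular, $\gamma$ does not act as the identity on $K_*(C_r^*(G))$.
\end{thm}

It follows that the relative assembly map of \cite{TXY} need not be surjective, even for an identity homomorphism (Corollary \ref{cor:relative}). We do not claim that $G$ itself is coarsely embeddable, and our method does not apply to exact groups.

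Several parts of the construction come from earlier work. The finite quotients are variants of the homology covers of Arzhantseva, Guentner and \v Spakula \cite{AGS}. The use of graphs as relators is due to Gromov \cite{Gro}. Homology covers were used as relators in \cite{AO,Os}, where the resulting groups have the Haagerup property and hence satisfy the conjecture. Likewise, the groupoid of a single nested, coarsely embeddable sequence of quotients is a-T-menable \cite{QSWZ}. The method of removing coefficients by imposing linear codes on the relators is taken from \cite{OAI}, which builds on Austin's lamplighter constructions \cite{Au}. We prove the version that we need.

Section \ref{sec:pre} collects the background results. In Section \ref{sec:free}, we construct the finite quotients and prove the spectral gap. In Section \ref{sec:group}, we define $\Gamma$ and embed it coarsely into Hilbert space. Section \ref{sec:coeff} introduces the coefficient algebras and the Kazhdan projection. The main theorems are proved in Section \ref{sec:main}.

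\section{Preliminaries}\label{sec:pre}

In this section, we state the known results that we use and prove two elementary lemmas.

\subsection{Coarse embeddings and the assembly map}

A \emph{$\gamma$-element} for $G$ is a class in $KK^G(\C,\C)$ that factors through a proper $G$-$C^*$-algebra and restricts to $1$ on every finite subgroup.

\begin{enumerate}
\item[(A1)] A finitely generated group is coarsely embeddable into Hilbert space if, for every $\ve>0$, it carries a positive definite kernel $k$ such that $k(g,g)=1$, $|1-k(g,g')|\le\ve$ for adjacent $g,g'$, and $k(g,g')\to0$ uniformly as $d(g,g')\to\infty$ \cite[Proposition 2.1]{DG}.
\item[(A2)] A coarsely embeddable group has a $\gamma$-element \cite{Tu2}. For a group with a $\gamma$-element, $\mu$ is injective for all coefficients, and its image is the image of $\gamma$ \cite{Ka,Tu2}.
\item[(A3)] The functor $A\mapsto KK_*^G(\underline EG,A)$ commutes with inductive limits \cite[Proposition 7.1]{CE}.
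\item[(A4)] If $V$ is a countable abelian group with a $\Gamma$-action, then the assembly map for $V\rtimes\Gamma$ with coefficients in $\C$ is isomorphic to the assembly map for $\Gamma$ with coefficients in $C^*(V)$ \cite[Theorem 3.3]{CE}.
\end{enumerate}

\begin{lem}\label{lem:MV}
Let $J_1,\dots,J_k$ be ideals of a $C^*$-algebra $J$. Suppose that $K_*(J/\bigcap_{i\in I}J_i)\otimes\Q=0$ for every nonempty $I\subseteq\{1,\dots,k\}$. Then $K_*(J/(J_1+\dots+J_k))\otimes\Q=0$.
\end{lem}

\begin{proof}
Put $J'=J_1+\dots+J_{k-1}$, so that $J'\cap J_k=\sum_{i<k}(J_i\cap J_k)$. By induction on $k$, the rational $K$-theory of $J/J'$ and of $J/(J'\cap J_k)$ vanishes. The latter algebra is the pull-back of $J/J'$ and $J/J_k$ over $J/(J'+J_k)$. Now apply the Mayer--Vietoris sequence.
\end{proof}

\subsection{Graphical small cancellation}\label{sec:sc}

Let $X_1,X_2,\dots$ be finite connected graphs whose edges are oriented and labelled by one finite alphabet, so that reduced paths carry reduced words. Let $L_1<L_2<\cdots$ be positive integers with $\girth(X_n)\ge20L_n$, and assume the following condition.
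\begin{enumerate}
\item[(SC)] If a reduced path of length $L_m$ in $X_m$ carries the same word as a path in $X_n$, where $n\ge m$, then $n=m$ and the paths differ by a label-preserving automorphism of $X_m$.
\end{enumerate}
Let $\Gamma$ be the group generated by the alphabet whose relations are the words on closed paths in all the $X_n$. Define $\Gamma_j$ in the same way from $X_1,\dots,X_j$. These presentations satisfy the condition $Gr'(1/20)$, and we have the following facts.

\begin{enumerate}
\item[(S1)] A label-preserving map from $X_n$ to the Cayley graph of $\Gamma$ is an isometric embedding with convex image \cite[Lemma 2.15]{GS}. We call the image a \emph{relator of level $n$}. By (SC), distinct relators of levels $m$ and $n$ share no reduced path of length $\min(L_m,L_n)$.
\item[(S2)] Every closed path in the Cayley graph bounds a \emph{reduced diagram}: each face is bounded by a simple cycle in a relator, and faces with a common edge belong to distinct relators \cite[Lemma 2.4]{GS}.
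\item[(S3)] Each $\Gamma_j$ is hyperbolic \cite[Theorem 2.16]{Gru}.
\end{enumerate}

We also need the ladder theorem. In a planar diagram, a \emph{spur} is a boundary vertex of degree one. A \emph{shell} is a face whose boundary consists of one exterior arc and at most three interior arcs. A \emph{ladder} is a chain of faces and edges in which only consecutive members meet. They meet in a vertex or an arc, called a \emph{rung}.

\begin{enumerate}
\item[(S4)] Suppose that a diagram has no interior vertex of degree one and that each interior face has at least six arcs. Then the diagram is a single vertex or face, or it is a ladder with a spur or shell at each end, or it has at least three spurs and shells in total \cite[Theorem 9.4]{MW}.
\end{enumerate}

By (S2) and (S4), a shortest word that is trivial in $\Gamma$ but not in $\Gamma_j$ contains, cyclically, more than half of a cycle of some $X_n$. Minimality forces $n>j$, so the word is longer than $10L_{j+1}$. Hence
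\begin{equation}\label{eq:balls}
\Gamma_j\to\Gamma\ \text{ is isometric on balls of radius }2L_{j+1}.
\end{equation}

The next lemma is a local form of the usual proof of property A for hyperbolic groups; compare \cite[Section 5.3]{BO}.

\begin{lem}\label{lem:average}
Given positive integers $\delta,D,N$ and $\ve>0$, the following holds for all large $T\in10\N$. Suppose that, in a Cayley graph of degree $N\ge2$, all geodesic triangles in balls of radius $10T$ are $\delta$-slim. Then one can assign equivariantly a nonnegative unit vector $\eta(x,y)\in\ell^2(B(x,T))$ to each pair with $d(x,y)=T$, so that
\[
\|\eta(x,y)-\eta(x',y')\|\le\ve\quad\text{whenever } d(x,x'),\,d(y,y')\le D.
\]
\end{lem}

\begin{proof}
Write $T=10r$ with $r>2\max(\delta,D)$. For $0\le t\le r+D$, let $A_t(x,y)$ be the set of vertices $v$ with $4r-t\le d(x,v)\le5r+t$ that lie on a geodesic from $B(x,t)$ to $B(y,t)$. These vertices are within $2\delta$ of a fixed geodesic from $x$ to $y$. Thus $r\le|A_t(x,y)|\le11rN^{2\delta+1}$. Also $A_t(x,y)\subseteq A_{t+D}(x',y')$ for $t\le r$. The functions $f_{x,y}=\sum_{t=0}^r1_{A_t(x,y)}$ therefore satisfy
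\[
\|f_{x,y}\|_1\ge r^2,\qquad \|f_{x,y}-f_{x',y'}\|_1\le22DrN^{2\delta+1}.
\]
Take $\eta(x,y)=(f_{x,y}/\|f_{x,y}\|_1)^{1/2}$.
\end{proof}

\section{Coarsely embeddable quotients of a free group}\label{sec:free}

In this section, we construct the sequences of finite groups described in the introduction.

Let $F$ be the free group on $S=\{a_1,a_2,a_3,b_1,b_2,b_3\}$. Let $\tau\in\Aut(F)$ exchange $a_j$ and $b_j$ for $j=1,2,3$.

\begin{lem}\label{lem:generate}
There are $\theta_1,\dots,\theta_k\in\Aut(F)$ such that the involutions $\tau_i=\theta_i\tau\theta_i^{-1}$ generate $\Aut(F)$.
\end{lem}

\begin{proof}
Since $\tau$ is an odd permutation of $S$, its normal closure contains all permutations of $S$. Modulo this normal closure, the Nielsen transformations $\rho_{xy}\colon x\mapsto xy$ therefore coincide. They are then trivial, since $\rho_{xz}=\rho_{xy}^{-1}\rho_{yz}\rho_{xy}\rho_{yz}^{-1}$. The same holds for the transformations $x\mapsto yx$. Together these transformations generate the subgroup of determinant $1$, and $\tau$ has determinant $-1$. So the conjugates of $\tau$ generate $\Aut(F)$. Finitely many suffice because $\Aut(F)$ is finitely generated.
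\end{proof}

Put $\widehat F=F\rtimes\langle\tau\rangle=\langle\tau\rangle*\langle a_1,a_2,a_3\rangle$. We regard $\widehat F$ as a subgroup of index $15$ in $PSL_2(\Z)=\Z/2*\Z/3$. Indeed, it is the stabilizer of a point in any transitive action on $15$ points in which $\Z/3$ acts freely and $\Z/2$ has exactly one fixed point.

Let $m$ be a power of a prime $p>30$, and let $M$ be the kernel of $\widehat F\to U=SL_2(\Z/m)/\{\pm1\}$. The group $U$ is generated by elements of $p$-power order, so it has no proper subgroup of index at most $30$. Hence $F$ maps onto $U$, and
\begin{equation}\label{eq:onto}
\widehat F=FM.
\end{equation}
The subgroup $M^2$ generated by the squares in $M$ is normal in $\widehat F$ and lies in $F$. For $1\le i\le k$, define the finite groups
\[
Y^i(m)=F/\theta_i(M\cap F),\qquad X^i(m)=F/\theta_i(M^2).
\]
We identify them with their Cayley graphs for $S$, whose edges are $x\to xs$. The graphs $Y^i(m)$ form an expander family, since $F$ is Zariski dense \cite[Theorem 1]{BV}. A nontrivial element of $M$ has an entry of absolute value at least $m-1$. Hence $\girth Y^i(m)\ge c\log m$ for a constant $c>0$, as in \cite{Ma}.

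\begin{lem}[cf.\ \cite{AGS}]\label{lem:walls}
There are a constant $c'$ and a nondecreasing function $\rho$ tending to infinity such that every $X^i(m)$ has a map to a Hamming cube whose induced distance $d_W$ satisfies $\rho(d)\le d_W\le c'd$.
\end{lem}

\begin{proof}
The automorphisms $\theta_i$ change word metrics by a bounded factor, so it suffices to treat $F/M^2$. The Cayley graph $\mathcal T$ of $\widehat F$ for $\tau,a_1,a_2,a_3$ is a $7$-regular tree. The torsion-free group $M$ acts freely on it. For $f\in\widehat F$, let $z(f)$ be the mod $2$ chain in the graph $M\backslash\mathcal T$ traced by the path from $1$ to $f$. Since $H_1(M;\Z/2)=M/M^2$, we have $z(f)=z(f')$ if and only if $M^2f=M^2f'$. Let $d_W(f,f')$ be the number of edges in $z(f)+z(f')$. Then $d_W\le3d$ on $F/M^2$.

Suppose that $f,f'\in F$ and $d_W(f,f')<\girth(M\backslash\mathcal T)$. The chain $z(f)+z(f')$ contains no cycle, so it is a path from $Mf$ to $Mf'$. Lifting it gives $w\in\widehat F$ of length $d_W(f,f')$ with $M^2fw=M^2f'$. Then $w\in F$, and its $S$-length is at most its length in $\mathcal T$. Thus $d_W\ge\min(d,\girth(M\backslash\mathcal T))$. The lemma follows, because this girth tends to infinity with $m$ and each quotient is finite.
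\end{proof}

Let $\mathcal R_i$ be the family of representations of $F$ on the spaces $\ell^2(X^i(m))$, and put
\[
\Delta=\sum_{s\in S}(2-s-s^{-1})\in C^*_{\max}(F).
\]

\begin{prop}\label{prop:gap}
There is $\kappa\in(0,1)$ with the following property. If a nontrivial irreducible unitary representation $\pi$ of $F$ is weakly contained in $\mathcal R_i$ for every $i$, then $\pi(\Delta)\ge\kappa$.
\end{prop}

\begin{proof}
\emph{Step 1: the summands of $\mathcal R_i$.} The representation $\ell^2(F/M^2)$ is the direct sum of the representations $\operatorname{Ind}_{M\cap F}^F\chi$, where $\chi$ is a character of $(M\cap F)/M^2$. Each $\chi$ extends to a character $\widehat\chi$ of the elementary abelian group $M/M^2$. By \eqref{eq:onto}, $\operatorname{Ind}_{M\cap F}^F\chi$ is the restriction of $\operatorname{Ind}_M^{\widehat F}\widehat\chi$ to $F$, so its equivalence class is $\tau$-invariant. Hence $\ell^2(X^i(m))$ is a direct sum of representations $\sigma$ such that $\sigma\circ\tau_i\cong\sigma$ and $\sigma$ acts on $\ell^2(Y^i(m))$ by translations multiplied by signs.

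We claim that, for some $\kappa_1>0$ independent of $\sigma$, the spectral subspace of $\sigma(\Delta)$ for $[0,\kappa_1]$ has dimension at most one. Normalize the counting measure, and let $\kappa_0$ be a common spectral gap of the $Y^i(m)$. If $f$ is a unit vector in this subspace, then the untwisted energy of $|f|$ is at most $\kappa_1$. Thus $\||f|-1\|^2\le2\kappa_1/\kappa_0$. If the dimension were at least two, we could apply this to real orthonormal vectors $f,f'$ and to $(f+f')/\sqrt2$. For small $\kappa_1$, this contradicts the inequality
\[
\big||x|-1\big|+\big||y|-1\big|+\big||x+y|-\sqrt2\big|\ge2-\sqrt2\qquad(x,y\in\mathbb R).
\]

\emph{Step 2: passing to $\pi$.} Let $e=\varphi(\Delta)$, where $0\le\varphi\le1$ is continuous, equals $1$ on $[0,\kappa_1/2]$, and vanishes on $[\kappa_1,\infty)$. Each $\sigma(e)$ has rank at most one. For $a\in C^*_{\max}(F)$, the operator $\sigma(eae)$ is therefore a scalar multiple of $\sigma(e^2)$. Since $\sigma\circ\tau_i\cong\sigma$, the operator $\sigma(\tau_i(eae))$ is the same multiple of $\sigma(\tau_i(e^2))$. So in every $\sigma$ the elements $eae$ commute with each other, the elements $\tau_i(eae)$ commute with each other, and
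\begin{equation}\label{eq:identity}
eae\cdot\tau_i(e^2)=e^2\cdot\tau_i(eae).
\end{equation}
By weak containment, these relations hold in $\pi$. As $\pi$ is irreducible, $\pi(e)$ and $\pi(\tau_i(e))$ have rank at most one.

Fix $0<\ve<1$, and suppose that $\pi(\Delta)$ has spectrum below $\kappa\le\kappa_1/2$. Then $\pi(e)$ is the projection onto a unit vector $\xi$ with $\|\pi(s)\xi-\xi\|^2<\kappa$ for all $s\in S$. The trivial character takes the value $1$ on $\tau_i(e)$. If $\kappa$ is small in terms of $\ve$, it follows that $\langle\pi(\tau_i(e))\xi,\xi\rangle\ge1-\ve$ for all $i$. The range of $\pi(\tau_i(e))$ is then spanned by a unit vector $\xi_i$ with $|\langle\xi,\xi_i\rangle|^2\ge1-\ve$. Equation \eqref{eq:identity} gives
\[
\langle\pi(a)\xi,\xi\rangle=\langle\pi(\tau_i(a))\xi_i,\xi_i\rangle\qquad(a\in C^*_{\max}(F)).
\]
Hence there is a unitary $w_i$ with $w_i\xi=\xi_i$ and $w_i\pi(a)w_i^*=\pi(\tau_i(a))$.

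\emph{Step 3: property (T).} By Lemma \ref{lem:generate}, every automorphism of $F$ is implemented in $\pi$ by a unitary, which is unique up to a scalar. Conjugation by these unitaries is a unitary representation of $\Aut(F)$ on the Hilbert--Schmidt operators. Each $\tau_i$ moves the unit vector $\pi(e)$ by at most $\sqrt{2\ve}$. Since $F$ has rank six, $\Aut(F)$ has property (T) \cite{KKN}. For a suitable fixed $\ve$, there is therefore an invariant operator within $1/2$ of $\pi(e)$. It is invariant under inner automorphisms, so it is a scalar. In dimension at least two, a rank one projection has Hilbert--Schmidt distance at least $1/\sqrt2$ from the scalars. Thus $\pi$ is a character. It is invariant under the Nielsen transformations, so it is trivial.
\end{proof}

\section{The small cancellation group}\label{sec:group}

In this section, we construct $\Gamma$ and prove that it is coarsely embeddable into Hilbert space.

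\subsection{Labellings with a common limit}\label{sec:labels}

We need small cancellation labellings whose local statistics have the same limit along all $k$ sequences. We also need this limit to be a factor of a Bernoulli shift. For this reason we give a direct construction in place of the one in \cite{Os}.

Let $i(n)\in\{1,\dots,k\}$ be congruent to $n$ modulo $k$. We shall choose rapidly increasing primes $p_n$ and put
\[
Y_n=Y^{i(n)}(p_n),\qquad L_n=\lfloor\girth(Y_n)/100\rfloor.
\]
There is a constant $K>1$ such that $|Y_n|\le K^{L_n}$ whenever $p_n$ is large.

Each edge of $Y_n$ will receive a \emph{symbol} in $\Z/q$. The \emph{symbol word} of a path records the letter in $S^{\pm1}$ and the symbol of each edge. Suppose that symbols have been chosen on $Y_m$. Consider any assignment of symbols to $Y_n$, where $n>m$, or to the Cayley tree of $F$. A vertex $y$ is an \emph{$m$-site} if some reduced path of length $L_m$ starting at $y$ has the same symbol word as a path in $Y_m$. An edge is \emph{marked} if it lies in $B(y,L_m)$ for some $m$-site $y$. Here $m$ ranges over $m<n$ in $Y_n$, and over all $m$ in the tree. The \emph{label} of an edge is the element of $Q=\Z/q\times\{0,1\}$ that records its symbol and whether it is marked.

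Let $\Omega^0=(\Z/q)^{F\times S}$, with its uniform product measure $\nu^0$, and let $\Omega=Q^{F\times S}$. Adding the marks defines an $F$-equivariant Borel map $\Phi\colon\Omega^0\to\Omega$. Using only the $m$-sites with $m\le n$ gives continuous equivariant maps $\Phi_n$, which converge pointwise to $\Phi$. Put $\nu=\Phi_*\nu^0$. The labelling of $Y_n$, pulled back by $f\mapsto yf$, defines a point $\omega_y\in\Omega$ for each $y\in Y_n$. Let $\nu_n$ be the average of the point masses at these $\omega_y$.

\begin{lem}\label{lem:labels}
Let $q$ be large in terms of $K$. Given the choices for $m<n$, and given any sufficiently large $p_n$, one can choose symbols on $Y_n$ so that:
\begin{enumerate}
\item distinct reduced paths of length $L_n$ have distinct symbol words;
\item every reduced path of length $L_n$ has an unmarked edge;
\item the marginals of $\nu_n$ and $(\Phi_{n-1})_*\nu^0$ on the ball of radius $n$ differ by at most $1/n$ in total variation.
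\end{enumerate}
Moreover, in the tree, the union of the balls $B(y,2L_m)$ over all $m$ and all $m$-sites $y$ has finite components $\nu^0$-almost surely.
\end{lem}

\begin{proof}
Choose the symbols independently and uniformly. A vertex $y$ is an $m$-site with probability at most $12^{L_m}|Y_m|q^{-L_m}\le\ve^{L_m}$, where $\ve=12K/q$. This event depends only on $B(y,L_m)$.

Let $P$ be a geodesic with $L$ vertices, in $Y_n$ or in the tree. Suppose that $P$ is covered by balls $B(y,2L_m)$ around $m$-sites. From a finite subcover, choose disjoint balls greedily in order of decreasing radius. The concentric balls of three times the radius cover $P$, and each contains at most $13L_m$ vertices of $P$. So the chosen balls satisfy $\sum L_m\ge L/13$. Their events are independent. Summing over all possible disjoint families bounds the probability that $P$ is covered by
\[
\ve^{L/26}\prod_{(y,m):\ d(y,P)\le2L_m}(1+\ve^{L_m/2})
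\le\ve^{L/26}\exp\Big(L\sum_m12^{2L_m+1}\ve^{L_m/2}\Big)\le(24K)^{-L}.
\]
The last inequality holds for large $q$, because the $L_m$ are distinct positive integers. A union bound over paths proves the last assertion of the lemma. It also shows that (2) fails with probability at most $2^{-L_n}$.

Consider two distinct reduced paths of length $L_n$ with the same letters. Their $t$-th edges are distinct for each $t$. Equality of their symbols consists of $L_n$ equations, and each edge occurs in at most two of them. These equations have rank at least $L_n/2$. So (1) fails with probability at most $|Y_n|^212^{L_n}q^{-L_n/2}$, which is at most $2^{-L_n}$ for large $q$.

Finally, the labels on a ball of radius $n$ depend only on the symbols within a distance that is independent of $p_n$. By Chebyshev's inequality, (3) holds with probability tending to one as $p_n\to\infty$.
\end{proof}

After labelling $Y_n$, choose $e_n$ so large that
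\[
X_n=X^{i(n)}(p_n^{e_n})\quad\text{satisfies}\quad\girth(X_n)\ge20nL_n.
\]
This graph is a regular cover of $Y_n$, and we give it the pulled back labels. The alphabet is $\{t_{s,a}:s\in S,\ a\in Q\}$, and an edge $x\to xs$ with label $a$ carries the letter $t_{s,a}$.

Condition (SC) holds. For $n=m$ it follows from Lemma \ref{lem:labels}(1). For $n>m$, a reduced path of length $L_m$ in $Y_n$ with a symbol word from $Y_m$ starts at an $m$-site, so all its edges are marked. By Lemma \ref{lem:labels}(2), its labels then differ from those of any path in $Y_m$. Let $\Gamma$ and $\Gamma_j$ be the groups of Section \ref{sec:sc}.

It remains to say how fast the primes grow. Once $X_1,\dots,X_j$ are chosen, let $\delta_j$ be a hyperbolicity constant of $\Gamma_j$, and put $D_j=1+2\max_{n\le j}\diam X_n$. Choose $T_j\ge j(2L_j+1)$ as in Lemma \ref{lem:average} for $\delta_j$, $D_j$, $N=24q$ and $\ve=1/j$. We require
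\begin{equation}\label{eq:sparse}
L_{j+1}\ge100T_j.
\end{equation}
By \eqref{eq:balls}, Lemma \ref{lem:average} then applies to $\Gamma$ with $T=T_j$. We also take all the primes large enough for Lemma \ref{lem:codes} below, whose requirement does not depend on the other choices. By Lemma \ref{lem:labels}(3),
\begin{equation}\label{eq:limit}
\nu_n\longrightarrow\nu\quad\text{weakly}.
\end{equation}

\subsection{Leaves and descents}

Let $\Omega_\infty\subseteq\Omega$ be the set of limits of points $\omega_y$ with $y\in Y_n$ and $n\to\infty$. It is compact and $F$-invariant, and it supports $\nu$. For $\omega\in\Omega_\infty$, the image of a label-preserving map from the tree labelled by $\omega$ to the Cayley graph of $\Gamma$ is called a \emph{limit leaf}. Each of its balls is a ball in relators of arbitrarily high level. So a limit leaf is an isometrically embedded convex tree, and it shares no reduced path of length $L_n$ with a relator of level $n$. A \emph{leaf} is a relator or a limit leaf.

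Let $C$ be a vertex or a leaf. The \emph{height} of $g\in\Gamma$ is $|g|_C=d(g,C)$. A \emph{descent} from $g$ is a shortest path from $g$ to $C$. By convexity, a descent meets each relator in a segment. If a descent starts in a relator $\Theta$, its last vertex in $\Theta$ is called an \emph{exit} of $\Theta$.

\begin{lem}\label{lem:ladder}
Let $C$ be a vertex or a leaf.
\begin{enumerate}
\item Any two exits of a relator $\Theta\neq C$ of level $n$ are at distance less than $L_n$.
\item Let $c,c'$ be descents from the endpoints $g,g'$ of an edge. Delete the first edge of $c$ if it is $gg'$. What remains is a concatenation of edges of $c'$ and of subpaths called \emph{sides}, with the following properties. Each side $\sigma$ lies in a relator $\Theta_\sigma$. If $\Theta_\sigma$ has level $n$, then $\sigma$ and $c'\cap\Theta_\sigma$ have length at least $5nL_n$. The distance from the initial vertex of $\sigma$ to $c'\cap\Theta_\sigma$ is at most $L_m$ if $\sigma$ directly follows a side of level $m$, and at most $1$ otherwise.
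\item If the edge $gg'$ lies in none of $c,c',C$, then it lies in a relator, of some level $n$, that contains the first $5nL_n$ edges of both $c$ and $c'$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $c,c'$ be the remaining parts of the descents after the two exits, and let $\alpha$ be a path in $\Theta$ joining the exits. For (2) and (3), let $\alpha$ be the edge $gg'$. If one of the descents starts with this edge, delete that edge from it and let $\alpha$ be trivial instead. In all cases, let $\beta$ be a path in $C$ joining the ends of $c$ and $c'$. Neither $\alpha$ nor $\beta$ has an edge in common with $c$ or $c'$.

Choose a reduced diagram bounded by these four paths with the fewest edges, allowing $\beta$ to vary, and also $\alpha$ in case (1). There is no spur in the interior of $\alpha$ or $\beta$. A face with an edge on $\beta$ does not belong to $C$, since otherwise we could delete that edge and reroute $\beta$ around the face. Likewise, in case (1), a face with an edge on $\alpha$ does not belong to $\Theta$.

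Attach one formal face along $\alpha$ and one along $\beta$, each with one new exterior edge. In the enlarged diagram, every interior arc of an original face of level $n$ has length at most $L_n$. Every exterior arc of such a face is geodesic, so it has at most half the length of the perimeter. The perimeter is at least $20nL_n$. Hence no original face is a shell, and every interior face has at least six arcs. There are no spurs. By (S4), the enlarged diagram is a ladder whose ends are the two formal faces. Its first rung is $\alpha$.

In case (1), either $\alpha$ is trivial or it lies in the intersection of $\Theta$ with another leaf. This proves (1). Each original face is bounded by two rungs, a subpath of $c$ and a subpath of $c'$. Both subpaths are geodesic, so each has length at least $10nL_n-2L_n\ge5nL_n$. The subpaths of $c$ are the sides, and the rungs give the distance bounds in (2). In case (3), the first rung is the edge $gg'$. It borders an original face, whose relator is the required one.
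\end{proof}

Let $\Theta\ne C$ be a relator of level $n$. A vertex $g\in\Theta$ is \emph{high} in $\Theta$ if
\[
|g|_C>\min_{x\in\Theta}|x|_C+2L_n,
\]
and \emph{low} in $\Theta$ otherwise.

\begin{lem}\label{lem:high}
The low vertices of a relator of level $n$ lie in a ball of radius $3L_n$ in that relator. Every vertex is high in at most one relator.
\end{lem}

\begin{proof}
The minimal height in $\Theta$ is attained at an exit $x$. A low vertex is within $2L_n$ of an exit, hence within $3L_n$ of $x$. All exits have height less than $|x|_C+L_n$, so a descent from a high vertex has its first $L_n$ edges in $\Theta$. By (S1), this determines $\Theta$.
\end{proof}

\subsection{The coarse embedding}

Let $\mathcal P$ be the set of relators. The action of $\Gamma$ on $\Gamma\sqcup\mathcal P$ has finite stabilizers. For a vertex or leaf $C$, let $c_g$ be the descent from $g$ whose word is lexicographically least.

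\begin{prop}\label{prop:partition}
Let $j\ge2$. For each vertex or leaf $C$ and each $g$ with $|g|_C\ge T_j$, there is a unit vector $\xi_C(g)\in\ell^2(\Gamma\sqcup\mathcal P)$, depending only on the path $c_g$, such that:
\begin{enumerate}
\item $\xi_{xC}(xg)=x\,\xi_C(g)$ for $x\in\Gamma$;
\item $\xi_C(g)$ is supported on vertices and relators within distance $2T_j$ of $g$;
\item $\|\xi_C(g)-\xi_C(g')\|\le6/\sqrt j$ for adjacent $g,g'$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $T=T_j$. Let $\psi$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be linear in between. For a relator $\Theta$ of level $n>j$ with $c_g\cap\Theta=c_g[a,b]$, put
\[
u_\Theta(g)=\psi\Big(\frac aT\Big)\Big(1-\psi\Big(\frac{b-a}{nL_n}\Big)\Big).
\]
Put $u_\Theta(g)=0$ for all other relators. If $u_\Theta(g)>0$, then $\Theta$ contains $c_g[2T,2T+L_n]$. By (S1), at most one $u_\Theta(g)$ is nonzero. Let $u(g)=\max_\Theta u_\Theta(g)$.

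We claim that $|u_\Theta(g)-u_\Theta(g')|\le3/j$ for adjacent $g,g'$. By symmetry, it suffices to bound $u_\Theta(g')$ from below when $u_\Theta(g)>0$. Apply Lemma \ref{lem:ladder}(2) to $c_g$ and $c_{g'}$. Call a side $\sigma$ \emph{foreign} if $\Theta_\sigma\ne\Theta$. A foreign side of level $m$ has fewer than $\min(L_m,L_n)$ edges in $c_g[a,b]$, so it can overlap this segment only at one of its ends. If it overlaps the initial end, its length is at most $2T+L_m$, and \eqref{eq:sparse} forces $m\le j$.

Some member of the concatenation therefore begins at a time $a_1\in[a,a+L_j]$. This member is an edge of $c_{g'}$ or a side in $\Theta$. Any side before it has length at most $3T$, and so has level at most $j$. Thus $c_g(a_1)$ is within $L_j$ of $c_{g'}\cap\Theta=c_{g'}[a',b']$, which gives $a'\le a+2L_j+1$. If some side lies in $\Theta$, then $b'-a'\ge5nL_n$. Otherwise all but at most $2L_n$ edges of $c_g[a,b]$ lie on $c_{g'}$, so $b'-a'\ge b-a-2L_n$. In both cases
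\[
u_\Theta(g')\ge u_\Theta(g)-\frac{2L_j+1}T-\frac2n\ge u_\Theta(g)-\frac3j.
\]

Next put $\eta(g)=\eta(g,c_g(T))$, as in Lemma \ref{lem:average}. Suppose that $u(g)<1$. Then every side that begins by time $T$ has level at most $j$. So $c_g(T)$ is within $\max_{n\le j}\diam X_n$ of $c_{g'}$, and hence within $D_j$ of $c_{g'}(T)$. This gives $\|\eta(g)-\eta(g')\|\le1/j$. The vectors
\[
\xi_C(g)=\sqrt{1-u(g)}\,\eta(g)+\sum_\Theta\sqrt{u_\Theta(g)}\,\delta_\Theta
\]
now have the required properties.
\end{proof}

\begin{thm}\label{thm:CE}
The group $\Gamma$ is coarsely embeddable into Hilbert space.
\end{thm}

\begin{proof}
We glue the embeddings of the relators as in \cite{DG2}. Fix $j$ and $t>0$. By Lemma \ref{lem:walls}, each relator $\Theta$ carries unit vectors $\zeta_\Theta(x)$ with $\langle\zeta_\Theta(x),\zeta_\Theta(x')\rangle=e^{-td_W(x,x')}$. In the formula for $\xi_C(g)$, replace $\delta_\Theta$ by $\delta_\Theta\otimes\zeta_\Theta(x)$, where $x$ is the first vertex of $c_g$ in $\Theta$. Whenever this term occurs, $d(g,x)\le2T_j$.

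For small $t$, the new vectors differ by at most $7/\sqrt j$ at adjacent vertices. If $d(g,g')>4T_j$, their inner product is at most $e^{-t\rho(d(g,g')-4T_j)}$. These bounds do not depend on $C$. Let $C$ be a vertex tending to infinity, and take a pointwise limit of the kernels along a subsequence. The theorem follows from (A1).
\end{proof}

\section{The coefficient algebras}\label{sec:coeff}

In this section, we construct a family of compact $\Gamma$-spaces, and a projection that will contradict the Baum--Connes conjecture for one of them.

\subsection{Affine subshifts}

We follow the method of \cite{OAI}, but use two nested codes on each relator. Fix a field $\F$ of prime order greater than $\max(12^5,2q)$, and regard $Q$ as a subset of $\F$. For $y\in Y_n$ and $s\in S^{\pm1}$, let $w_n(y,s)\in Q$ be the label of the edge between $y$ and $ys$.

\begin{lem}\label{lem:codes}
If $p_n$ is large, there are affine subspaces $\mathcal E_n\subset\mathcal E_n^+$ of $\F^{Y_n\times S^{\pm1}}$, with $w_n\in\mathcal E_n^+\setminus\mathcal E_n$, such that:
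\begin{enumerate}
\item any values prescribed over a ball of radius $3L_n$ are taken by an element of $\mathcal E_n$;
\item for $w\in\mathcal E_n^+\setminus\{w_n\}$, the edges $y\to ys$ with $s\in S$ and $w(y,s)=w_n(y,s)$ can be reoriented so that at most two of them leave each vertex.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r=\lfloor2^{\girth(Y_n)/4}\rfloor$ and $d=\lfloor r/2\rfloor-1$. Note that $r$ is at least a fixed positive power of $|Y_n|$. Choose a uniformly random linear map $\Lambda\colon\F\times\F^d\to\F^{Y_n\times S^{\pm1}}$, and put
\[
\mathcal E_n^+=w_n+\Lambda(\F\times\F^d),\qquad\mathcal E_n=w_n+\Lambda(\{1\}\times\F^d).
\]
There are at most $12^{3L_n+2}\le d/2$ coordinates over a ball of radius $3L_n$. So (1) fails with probability at most $|Y_n||\F|^{-d/2}$.

The graph $Y_n$ has at most $|Y_n|12^{2r}$ subtrees with $r$ edges. The probability that $\Lambda(v)$ vanishes on the edges of one of them, for some $v\ne0$, is at most $|Y_n|12^{2r}|\F|^{-r/2}$. Both probabilities tend to zero, so we can avoid both events. Then $\Lambda$ is injective, and the components of the graph in (2) have at most $r$ vertices. A subgraph of $Y_n$ with all degrees at least three has at least $2^{\girth(Y_n)/2-1}>r$ vertices. Repeatedly removing a vertex of degree at most two therefore gives the required orientation.
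\end{proof}

A relator $\Theta$ of level $n$ has a unique label-preserving map to $Y_n$. We use it to regard elements of $\mathcal E_n^+$ as functions on $\Theta\times S^{\pm1}$.

\begin{defn}
For $N\subseteq\N$, let $\Xi_N$ be the set of functions $\phi\colon\Gamma\times S^{\pm1}\to\F$ whose restriction to each relator of level $n$ lies in $\mathcal E_n^+$ if $n\in N$, and in $\mathcal E_n$ if $n\notin N$. We call these restrictions \emph{$N$-allowed}.
\end{defn}

Each $\Xi_N$ is a compact $\Gamma$-invariant affine space. For a leaf $C$, let $w_C\colon C\times S^{\pm1}\to Q$ record the labels of its edges, as $w_n$ does for $Y_n$. We topologize the set of leaves by convergence on finite sets of edges.

\begin{lem}\label{lem:extend}
\leavevmode
\begin{enumerate}
\item Let $C$ be a vertex or a leaf, and let $R\ge0$. Suppose that $\phi$ is defined over $\{g:|g|_C\le R\}$ and agrees on each relator, where defined, with an $N$-allowed function. Then $\phi$ extends to an element of $\Xi_N$.
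\item There is a continuous equivariant map $C\mapsto\phi_C$ on the space of leaves such that $\phi_C|_C=w_C$. Here $\phi_C\in\Xi_{\{n\}}$ if $C$ is a relator of level $n$, and $\phi_C\in\Xi_\emptyset$ if $C$ is a limit leaf.
\end{enumerate}
\end{lem}

\begin{proof}
We extend $\phi$ by induction on the height. In a relator $\Theta\ne C$, all low vertices come before all high vertices. If $\Theta$ has a high vertex of height at most $R$, choose an allowed function on $\Theta$ that extends the given values. Otherwise, wait until the values at its low vertices are defined, and then choose an allowed function that extends them. This is possible by Lemmas \ref{lem:high} and \ref{lem:codes}(1). At a new vertex that is high in $\Theta$, use the function chosen for $\Theta$. At a new vertex that is high in no relator, use $0$. By Lemma \ref{lem:high}, these rules do not conflict. This proves (1).

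For (2), start from $w_C$ with $R=0$. Every other relator meets $C$ only in low vertices. At each choice, take the first suitable element of $\mathcal E_n$ in a fixed ordering. The construction is then equivariant. A vertex $g$ can be high only in relators with $L_n<|g|_C$, and only finitely many of these contain $g$. By induction on the height, the value of $\phi_C$ at $g$ is a locally constant function of $C$.
\end{proof}

Let $B=C(\Xi_\N)\rtimes_{\max}\Gamma$. For $\phi\in\Xi_\N$, the regular representation $\pi_\phi$ of $B$ on $\ell^2(\Gamma)$ is given by
\[
(\pi_\phi(au_t)f)(g)=a(g^{-1}\phi)f(gt)\qquad(a\in C(\Xi_\N),\ t\in\Gamma).
\]
The norm of $b\in B$ in $C(\Xi_N)\rtimes_r\Gamma$ is $\|b\|_N=\sup_{\phi\in\Xi_N}\|\pi_\phi(b)\|$.

An edge $g\to gt_{s,a}$ is \emph{enabled} by $\phi$ if $\phi(g,s)=a=\phi(gt_{s,a},s^{-1})$. The enabled edges form a graph of degree at most $12$. A leaf $C$ is \emph{active} if $\phi|_C=w_C$. An active leaf is a component of the enabled graph. Let $E_{s,a}\subseteq\Xi_\N$ be the clopen set on which $1\to t_{s,a}$ is enabled. Define partial isometries $v_s$ and a positive element $\Delta_B$ of $B$ by
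\[
v_s=\sum_{a\in Q}1_{E_{s,a}}u_{t_{s,a}},\qquad\Delta_B=\sum_{s\in S}(2-v_s-v_s^*).
\]
On an active relator of level $n$, the operators $\pi_\phi(v_s)$ give the regular representation of $X_n$.

\begin{lem}\label{lem:inactive}
For every $\phi\in\Xi_\N$, we have $\pi_\phi(\Delta_B)\ge1$ on the functions that vanish on all active relators.
\end{lem}

\begin{proof}
Take $C=\{1\}$. We orient the enabled edges outside the active relators as follows. If an edge is the first edge of $c_g$, orient it away from $g$. By Lemma \ref{lem:ladder}(3), any other edge lies in a relator in which both its endpoints are high. That relator is not active, so we may use the orientation pulled back from Lemma \ref{lem:codes}(2). By Lemma \ref{lem:high}, at most three edges leave each vertex. For an edge oriented from $x$ to $y$, use
\[
2|f(x)f(y)|\le\sqrt3\,|f(x)|^2+|f(y)|^2/\sqrt3.
\]
Summing gives $\langle\pi_\phi(\Delta_B)f,f\rangle\ge(12-3\sqrt3-9/\sqrt3)\|f\|^2\ge\|f\|^2$.
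\end{proof}

\subsection{The Kazhdan projection}

For $I\subseteq\{1,\dots,k\}$, put
\[
N(I,m)=\{n\ge m:i(n)\in I\},\qquad J_I=\{b\in B:\lim_{m\to\infty}\|b\|_{N(I,m)}=0\}.
\]
Each $J_I$ is an ideal of $B$ contained in $J_\emptyset$, and $B/J_\emptyset=C(\Xi_\emptyset)\rtimes_r\Gamma$. Write $J_i=J_{\{i\}}$.

\begin{lem}\label{lem:intersect}
If $I\neq\emptyset$, then $J_I=\bigcap_{i\in I}J_i$.
\end{lem}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:norms}
\lim_{m\to\infty}\|b\|_{N(I,m)}=\limsup_{n\to\infty,\ i(n)\in I}\|b\|_{\{n\}}\qquad(b\in B).
\end{equation}
The inequality $\ge$ is clear. For the converse, we may assume that $b=\sum_{|t|\le R}a_tu_t$, where each $a_t$ depends only on the coordinates over $B(1,R)$. Put $c_b=6R\sum_t\|a_t\|$.

Fix $j$, take $m$ with $L_m>2T_j+2R$, and let $\phi\in\Xi_{N(I,m)}$. Given a finitely supported unit vector $f$, choose a vertex $C$ far from its support. Near this support, define $W\delta_g=\delta_g\otimes\xi_C(g)$. Proposition \ref{prop:partition} gives $\|W\pi_\phi(b)f-(\pi_\phi(b)\otimes1)Wf\|\le c_b/\sqrt j$. Hence
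\[
\|\pi_\phi(b)\|\le\frac{c_b}{\sqrt j}+\sup_{P\in\Gamma\sqcup\mathcal P}\big\|\pi_\phi(b)\,1_{\{g:\,|g|_P\le2T_j\}}\big\|.
\]
The term for $P$ depends only on $\phi$ over $\{g:|g|_P\le2T_j+2R\}$. A relator other than $P$ of level at least $m$ meets this set only in vertices that are low for the height $|\cdot|_P$. By Lemma \ref{lem:extend}(1), the restriction of $\phi$ extends to $\Xi_{\{n\}}$ if $P$ is a relator of level $n\in N(I,m)$, and to $\Xi_\emptyset$ otherwise. Since $\Xi_\emptyset\subseteq\Xi_{\{n\}}$, the supremum is at most $\sup_{n\in N(I,m)}\|b\|_{\{n\}}$. Let $m\to\infty$ and then $j\to\infty$.
\end{proof}

Let $\varphi_0$ be a continuous real function with $\varphi_0(0)=1$ that vanishes on $[\kappa,\infty)$, where $\kappa$ is given by Proposition \ref{prop:gap}. Put $p=\varphi_0(\Delta_B)$.

\begin{prop}\label{prop:projection}
The element $p$ lies in $J_\emptyset$, and its image in $J_\emptyset/(J_1+\dots+J_k)$ is a projection.
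\end{prop}

\begin{proof}
No relator is active for a point of $\Xi_\emptyset$. So $p\in J_\emptyset$ by Lemma \ref{lem:inactive}.

Let $\sigma$ be an irreducible representation of the unital $C^*$-algebra generated by the $v_s$ in $B/(J_1+\dots+J_k)$. Suppose that $\sigma(\Delta_B)$ has spectrum below $\kappa$. For each $i$, the representation $\sigma$ is weakly contained in the restrictions of the $\pi_\phi$ with $\phi\in\Xi_{N(\{i\},1)}$. By Lemma \ref{lem:inactive}, these are direct sums of members of $\mathcal R_i$ and representations in which $\Delta_B\ge1$. The kernel of $\sigma$ is prime, so $\sigma$ is weakly contained in one of these two families. It must be $\mathcal R_i$.

Thus the $\sigma(v_s)$ are unitaries, and they define an irreducible representation of $F$ that is weakly contained in every $\mathcal R_i$. It is trivial by Proposition \ref{prop:gap}, so $\sigma(\Delta_B)=0$. Hence the spectrum of $\Delta_B$ in $B/(J_1+\dots+J_k)$ misses $(0,\kappa)$.
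\end{proof}

\subsection{A representation by compact operators}

We shall detect the class of $p$ by its rank in a suitable representation.

\begin{lem}\label{lem:Bernoulli}
The kernel of $C(\Omega_\infty)\rtimes_{\max}F\to C(\Omega_\infty)\rtimes_rF$ acts by compact operators in the Koopman representation on $L^2(\Omega_\infty,\nu)$.
\end{lem}

\begin{proof}
We first prove the same statement for $(\Omega^0,\nu^0)$, by Ozawa's argument for wreath products \cite[Section 15.3]{BO}. The Fourier transform identifies this Koopman representation $\pi^0$ with the affine action of $H\rtimes F$ on $\ell^2(H)$, where $H=\bigoplus_F(\Z/q)^S$. For $0\ne v\in H$, put $n(v)=\sum_{f\in\supp v}(1+|f|)$. Let $m_v$ be the probability measure on $\supp v$ with weights $(1+|f|)/n(v)$, and let $m_0=\delta_1$. As $v$ leaves finite sets, $n(v)\to\infty$ and $|\supp v|/n(v)\to0$. So, for fixed $w\in H$ and $s\in S$,
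\[
\|m_{v+w}-m_v\|_1\to0,\qquad\|m_{sv}-sm_v\|_1\to0.
\]
The isometry $\delta_v\mapsto\delta_v\otimes m_v^{1/2}$ therefore intertwines $\pi^0$ and $\pi^0\otimes\lambda_F$ modulo compact operators. The latter representation factors through the reduced crossed product, which proves the statement for $\Omega^0$.

Now let $b$ lie in the kernel in the lemma. Since $F$ is exact, $b$ lifts to an element of $C(\Omega)\rtimes_{\max}F$, still denoted by $b$, whose reduced norm is zero. Let $\sigma$ and $\sigma_n$ be the representations of this algebra on $L^2(\Omega^0,\nu^0)$ defined by $\Phi$ and $\Phi_n$. The representation in the lemma is contained in $\sigma$. Each $\sigma_n(b)$ is compact, because $\Phi_n$ is continuous. It remains to show that $\sigma_n(b)\to\sigma(b)$ in norm.

Approximate $b$ within $\ve$ by $b_0=\sum_{|f|\le R}u_fa_f$, where the $a_f$ depend only on the labels in $B(1,R)$. The reduced norm of $b_0$ is at most $\ve$. Take $n$ with $L_n\ge3R$. Let $E\subseteq\Omega^0$ be the event that $1$ lies within $L_m+R$ of an $m$-site for some $m>n$. Then
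\[
\sigma(b_0)-\sigma_n(b_0)=(\sigma(b_0)-\sigma_n(b_0))1_E.
\]
Consider the equivalence relation on $E$ generated by the group elements of length at most $2R$. By the last assertion of Lemma \ref{lem:labels}, almost all its classes are finite. Thus $1_E\sigma(b_0^*b_0)1_E$ is a direct integral of compressions of regular representations of $b_0^*b_0$ to finite sets. It follows that $\|\sigma(b_0)1_E\|\le\ve$, and likewise for $\sigma_n$. Hence $\|\sigma(b)-\sigma_n(b)\|\le4\ve$.
\end{proof}

Let $Z$ be the locally compact $\Gamma$-space of limit leaves. The leaves through $1$ form a compact open subset, identified with $\Omega_\infty$, which meets every orbit. The restriction of the groupoid $Z\rtimes\Gamma$ to this subset is $\Omega_\infty\rtimes F$. So $\nu$ extends to a $\Gamma$-invariant Radon measure $\widetilde\nu$ on $Z$. Let $\pi$ be the Koopman representation of $B$ on $L^2(Z,\widetilde\nu)$, in which $C(\Xi_\N)$ acts through the map $C\mapsto\phi_C$.

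\begin{prop}\label{prop:compact}
The representation $\pi$ vanishes on $J_1,\dots,J_k$ and maps $J_\emptyset$ to compact operators. Moreover, $\pi(p)\ne0$.
\end{prop}

\begin{proof}
Let $\widetilde\nu_n$ be the counting measure on the relators of level $n$, divided by $|Y_n|$. It is $\Gamma$-invariant, and its restriction to the leaves through $1$ corresponds to $\nu_n$. By \eqref{eq:limit}, $\widetilde\nu_n\to\widetilde\nu$ vaguely on the space of all leaves. Define $\pi_n$ on $L^2(\widetilde\nu_n)$ in the same way as $\pi$. Relators have finite stabilizers, so $\|\pi_n(b)\|\le\|b\|_{\{n\}}$. Since $C\mapsto\phi_C$ is continuous, the matrix coefficients of $\pi_n$ at compactly supported continuous functions converge to those of $\pi$. Hence
\[
\|\pi(b)\|\le\liminf_{n\to\infty}\|b\|_{\{n\}}\qquad(b\in B),
\]
and $\pi$ vanishes on each $J_i$.

Every limit leaf $C$ is active for $\phi_C$. So the vector $1_{\Omega_\infty}$ is fixed by all $\pi(v_s)$, and hence by $\pi(p)$.

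Let $\chi_R$ be the characteristic function of the compact open set $\{C\in Z:d(1,C)\le R\}$. For $f$ supported where $d(1,C)\ge T_j$, put $(Wf)(C)=f(C)\xi_C(1)$. Let $\lambda$ be the representation of $\Gamma$ on $\ell^2(\Gamma\sqcup\mathcal P)$. For $b$ as in the proof of Lemma \ref{lem:intersect} and for large $R$, Proposition \ref{prop:partition} gives
\[
\big\|\big(W\pi(b)-(\pi\otimes\lambda)(b)W\big)(1-\chi_R)\big\|\le c_b/\sqrt j.
\]
By Fell absorption, $\pi\otimes\lambda$ factors through $C(\Xi_\emptyset)\rtimes_r\Gamma$. Letting $j\to\infty$ and using density, we obtain
\begin{equation}\label{eq:far}
\limsup_{R\to\infty}\|\pi(b)(1-\chi_R)\|\le\|b\|_\emptyset\qquad(b\in B).
\end{equation}

Now let $b\in J_\emptyset$, viewed as a multiplier of $C_0(Z)\rtimes_{\max}\Gamma$. Then $b\chi_R$ lies in the kernel of $C_0(Z)\rtimes_{\max}\Gamma\to C_0(Z)\rtimes_r\Gamma$. The projection $1_{\Omega_\infty}$ is full, so this kernel is generated as an ideal by the kernel in Lemma \ref{lem:Bernoulli}. Thus $\pi(b)\chi_R$ is compact for every $R$. By \eqref{eq:far}, so is $\pi(b)$.
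\end{proof}

\section{Main results}\label{sec:main}

We now combine the preceding constructions. Both theorems of the introduction follow from the next statement.

\begin{thm}\label{thm:technical}
There are $I\subseteq\{1,\dots,k\}$ and $m\in\N$ such that the assembly map for $\Gamma$ with coefficients in $C(\Xi_{N(I,m)})$ is not a rational isomorphism.
\end{thm}

\begin{proof}
Suppose that all these assembly maps are rational isomorphisms, including the one for $I=\emptyset$. Fix $I\ne\emptyset$. As $m$ increases, the spaces $\Xi_{N(I,m)}$ decrease to $\Xi_\emptyset$. Hence
\[
\varinjlim_mC(\Xi_{N(I,m)})=C(\Xi_\emptyset),\qquad\varinjlim_m\big(C(\Xi_{N(I,m)})\rtimes_r\Gamma\big)=B/J_I.
\]
By (A3), the assembly map for $C(\Xi_\emptyset)$ factors as
\[
KK_*^\Gamma(\underline E\Gamma,C(\Xi_\emptyset))\longrightarrow K_*(B/J_I)\longrightarrow K_*(B/J_\emptyset).
\]
The first map and the composition are rational isomorphisms. So the second map is one too, and $K_*(J_\emptyset/J_I)\otimes\Q=0$. Lemmas \ref{lem:intersect} and \ref{lem:MV} now give
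\[
K_0\big(J_\emptyset/(J_1+\dots+J_k)\big)\otimes\Q=0.
\]
By Propositions \ref{prop:projection} and \ref{prop:compact}, this algebra contains a projection that $\pi$ maps to a nonzero projection of finite rank. The homomorphism to $\Z$ induced by $\pi$ shows that its class has infinite order. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The group $\Gamma$ is coarsely embeddable by Theorem \ref{thm:CE}. Let $\Xi$ be the space in Theorem \ref{thm:technical}. The assembly map for $C(\Xi)$ is injective by (A2), so it is not rationally surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $V$ be the $\F$-vector space of functions on $\Xi$ spanned by the constant $1$ and the coordinate functions. It has $13$ generators as a $\Gamma$-module, so $G=V\rtimes\Gamma$ is finitely generated. Since $\Xi$ is defined by affine equations, evaluation identifies it with the set of linear functionals on $V$ that send $1$ to $1$. This is a clopen invariant subset of the dual group of $V$. Hence $C(\Xi)$ is an equivariant direct summand of $C^*(V)$. Part (2) follows from Theorem \ref{thm:A} and (A4).

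An extension of coarsely embeddable groups contains no weakly embedded expander \cite[Proposition 2]{AT}. It remains to find a $\gamma$-element for $G$. Pull back a $\gamma$-element of $\Gamma$. The resulting class restricts to $1$ on all finite subgroups of $G$. It factors through a $C_0(P)$-algebra $\mathcal A$, where $P$ is a proper $\Gamma$-space. Since $V$ is abelian, the groupoid $P\rtimes G$ is amenable. By Tu's theorem \cite{Tu1}, the identity of $C_0(P)$ in $KK^{P\rtimes G}$ factors through a proper $P\rtimes G$-algebra $\mathcal A'$. So the identity of $\mathcal A$ in $KK^G$ factors through the proper $G$-algebra $\mathcal A\otimes_{C_0(P)}\mathcal A'$. The pulled back class is therefore a $\gamma$-element for $G$. The last assertion of the theorem follows from (A2).
\end{proof}

For a homomorphism $h\colon G\to G'$ whose domain has a $\gamma$-element, Tian, Xie and Yu \cite{TXY} construct an asymptotic morphism $h_\gamma$ between the suspended and stabilized reduced group $C^*$-algebras. Its mapping cone $C^*_\gamma(G,G')$ is the target of their relative assembly map.

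\begin{cor}\label{cor:relative}
Let $G$ be the group of Theorem \ref{thm:B}, and let $h$ be its identity map. Then the relative assembly map $K_*^{G,G}(\underline EG,\underline EG)\to K_*(C^*_\gamma(G,G))$ is not rationally surjective.
\end{cor}

\begin{proof}
The domain is zero. For the identity map, $h_\gamma$ is the descent of $\gamma$, so its image in $K_*(C_r^*(G))$ is the image of $\mu$. By Theorem \ref{thm:B}, $h_\gamma$ is not a rational isomorphism on $K$-theory. Hence its mapping cone has nonzero rational $K$-theory.
\end{proof}

\begin{rmk}
The group in Theorem \ref{thm:A} can be taken finitely presented. Each choice in Section \ref{sec:labels} can be made by a finite search, so $\Gamma$ can be taken recursively presented. The proof of Higman's embedding theorem in \cite[Chapter IV, Section 7]{LS} builds a finitely presented overgroup from $\Gamma$ and free groups by direct products, amalgamated free products and HNN extensions. These operations preserve coarse embeddability \cite{DG}. Inducing $C(\Xi)$ to the overgroup preserves the assembly map \cite{CE}, and adjoining a unit gives a compact coefficient space.
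\end{rmk}

\begin{thebibliography}{99}

\bibitem{AGS} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012), 22--36.

\bibitem{AO} G. Arzhantseva and D. Osajda, \emph{Graphical small cancellation groups with the Haagerup property}, arXiv:1404.6807.

\bibitem{AT} G. Arzhantseva and R. Tessera, \emph{Relative expanders}, Geom. Funct. Anal. 25 (2015), 317--341.

\bibitem{Au} T. Austin, \emph{Rational group ring elements with kernels having irrational dimension}, Proc. London Math. Soc. 107 (2013), 1424--1448.

\bibitem{BCH} P. Baum, A. Connes and N. Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994), 240--291.

\bibitem{BV} J. Bourgain and P. Varj\'u, \emph{Expansion in $SL_d(\Z/q\Z)$, $q$ arbitrary}, Invent. Math. 188 (2012), 151--173.

\bibitem{BO} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

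\bibitem{CE} J. Chabert and S. Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. 6 (2001), 127--183.

\bibitem{DG} M. Dadarlat and E. Guentner, \emph{Constructions preserving Hilbert space uniform embeddability of discrete groups}, Trans. Amer. Math. Soc. 355 (2003), 3253--3275.

\bibitem{DG2} M. Dadarlat and E. Guentner, \emph{Uniform embeddability of relatively hyperbolic groups}, J. Reine Angew. Math. 612 (2007), 1--15.

\bibitem{Gro} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem{Gru} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015), 2051--2078.

\bibitem{GS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018), 2501--2552.

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.

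\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002), 330--354.

\bibitem{KKN} M. Kaluba, D. Kielak and P. Nowak, \emph{On property (T) for $\Aut(F_n)$ and $SL_n(\Z)$}, Ann. of Math. 193 (2021), 539--562.

\bibitem{Ka} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147--201.

\bibitem{La} V. Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012), 1--197.

\bibitem{LS} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{Ma} G. Margulis, \emph{Explicit constructions of graphs without short cycles and low density codes}, Combinatorica 2 (1982), 71--78.

\bibitem{MW} J. McCammond and D. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002), 599--644.

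\bibitem{OAI} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, 23 September 2026, github.com/openai/math.

\bibitem{Os} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020), 159--191.

\bibitem{QSWZ} Y. Qiao, H. Song, Y. Wang and J. Zhang, \emph{A-T-menability and metric amenability for HLS groupoids}, arXiv:2610.39479.

\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002), 807--834.

\bibitem{TXY} G. Tian, Z. Xie and G. Yu, \emph{Strong relative Novikov conjecture for coarsely embeddable groups}, arXiv:2310.00379.

\bibitem{Tu1} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999), 215--264.

\bibitem{Tu2} J.-L. Tu, \emph{The gamma element for groups which admit a uniform embedding into Hilbert space}, Oper. Theory Adv. Appl. 153, Birkh\"auser, 2005, 271--286.

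\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.

\end{thebibliography}

\end{document}
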